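# The Makov–Payne law for charged defects in the nonlinear reduced Hartree–Fock model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite-size error in the supercell energy of a charged defect in an insulating crystal, in the nonlinear reduced Hartree–Fock (rHF) model. The defect may be arbitrarily strong and may have degenerate or partly filled levels. The error is the screened Madelung term of order $L^{-1}$, plus an explicit term of order $L^{-3}$, plus $O(L^{-4}\log L)$. We also show that the density induced by a charged defect is never integrable, which disproves a conjecture of Cancès and Lewin.

## 1. Problem and results

Energies of charged defects are computed in periodic supercells of side $L$. They are then corrected with the formula of Leslie–Gillan [LG] and Makov–Payne [MP], or a refinement such as [FNV]. These formulas come from macroscopic electrostatics. The problem is to derive them from a nonlinear quantum model.

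### 1.1 The model

Let $\mathcal R=\sum_{j=1}^3\mathbb Zb_j$ be a lattice with cell $\Gamma=\sum_j[-\frac12,\frac12)b_j$, reciprocal lattice $\mathcal R^*$ and Brillouin zone $\Gamma^*$. The host crystal has a smooth periodic nuclear density $\mu\ge0$ with $\int_\Gamma\mu=Z\ge1$. Its rHF ground state $\gamma_0$, with density $\rho_0$, satisfies

$$\gamma_0=\mathbf 1(H_0<0),\quad H_0=-\tfrac12\Delta+U_0-\varepsilon_F,\quad -\Delta U_0=4\pi(\rho_0-\mu),\quad \int_\Gamma U_0=0 .$$

In particular $U_0\in C^1$. We assume that **the host is an insulator**: $0\notin\operatorname{spec}H_0$. The Fermi level $\varepsilon_F$ is any point of the gap.

A defect is a real, compactly supported $\nu\in L^2(\mathbb R^3)$. Its energy, defined in [CDL], is

$$J=\min_{0\le\gamma_0+Q\le1}\Big\{\operatorname{Tr}|H_0|(Q^{++}-Q^{--})+\tfrac12D(\rho_Q-\nu)-\int U_0\nu\Big\}.$$

Here $D$ is the Coulomb quadratic form, $Q^{--}=\gamma_0Q\gamma_0$ and $Q^{++}=(1-\gamma_0)Q(1-\gamma_0)$. Fix a minimizer $Q$ and set

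$$N=\operatorname{Tr}_0Q:=\operatorname{Tr}(Q^{++}+Q^{--}),\quad q=\int\nu-N,\quad U=(\rho_Q-\nu)*|x|^{-1},\quad H=H_0+U.$$

Thus $q$ is the charge of the defect.

On $\mathbb T_L=\mathbb R^3/L\mathcal R$, let $D_L$ be the periodic Coulomb form with the zero mode removed. Write $f^{\rm per}=\sum_{R\in L\mathcal R}f(\cdot+R)$. For $0\le\gamma\le1$ put

$$\mathcal F_L^\nu(\gamma)=\operatorname{Tr}(-\tfrac12\Delta-\varepsilon_F)\gamma+\tfrac12D_L(\rho_\gamma-\mu-\nu^{\rm per}).$$

The supercell defect energies at fixed charge and at fixed Fermi level are

$$E_L=\inf_{\operatorname{Tr}\gamma=ZL^3+N}\mathcal F^\nu_L-\inf_{\operatorname{Tr}\gamma=ZL^3}\mathcal F_L^0,\qquad J_L=\inf\mathcal F_L^\nu-\inf\mathcal F^0_L .$$

We use three published facts. For their setting on a general lattice, see [CL] and [GL, §2].

- **(F1)** [CDL, Thm 2]. Minimizers exist, $\rho_Q\in L^2$, and $D(\rho_Q)<\infty$. The essential spectra of $H$ and $H_0$ agree. Moreover $\gamma_0+Q=\mathbf 1(H<0)+\delta$, where $0\le\delta\le1$ has range in $\ker H$.
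- **(F2)** [CDL, Thm 5]. $J_L\to J$. We use this only to identify the constant term of our expansion.
- **(F3)** [HLS, Lemma 2]. If $\gamma_0+Q'$ is an orthogonal projector, $Q'$ is Hilbert–Schmidt and its operator norm is below $1$, then $\operatorname{Tr}_0Q'=0$.

### 1.2 Previous results

Cancès, Deleurence and Lewin proved (F2) without a rate. The best quantitative result I know is due to Gontier and Lahbabi [GL]. For small $\|\nu\|_2$, they show that $J_L-J$ is a Madelung term of order $q^2/L$, up to

$$O\big(\|\nu\|_2^3+\|\nu\|_2^2L^{-3}+\|\nu\|_2e^{-cL}\big).$$

The first error does not decay with $L$. So this establishes the law in linear response, but gives no rate for any fixed nonzero defect. They also leave open the relation with the fixed-charge problem used in computations.

Cancès and Lewin [CL] proved that $\rho_Q\notin L^1$ for small charged defects in anisotropic crystals. They conjectured that $\rho_Q\in L^1$ in isotropic crystals [CL, §4].

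The long-range behaviour of the linear response was analysed further by Cancès, Levitt and Thomas [CLT]. Sharp nonlinear supercell estimates are known for short-range atomistic models [BO].

### 1.3 New results

Let $\chi$ be the independent-particle polarizability of the host, and put $\mathcal A=-\Delta/4\pi-\chi$. Section 4 constructs the following objects.

For small $k$ there is a Bloch wave $e_k=e^{ik\cdot x}w_k$, with $w_k$ periodic of mean $1$, such that

$$\mathcal Ae_k=\lambda(k)e^{ik\cdot x},\qquad 4\pi\lambda(k)=k\cdot\epsilon k+\lambda_4(k)+O(|k|^6),\qquad w_k=1+ik\cdot\theta+O(|k|^2).\tag{1}$$

Here $\epsilon\ge1$ is the macroscopic dielectric matrix, $\lambda_4$ is a quartic form, and $\theta=(\theta_1,\theta_2,\theta_3)$ is real and periodic with mean zero.

The dipole $p$ and the symmetric second moment $\Theta$ of the defect are defined through $s_U(k)=-\int(\mathcal AU)\,\overline{e_k}$:

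$$\operatorname{Re}s_U(k)=q-\tfrac12k\cdot\Theta k+o(|k|^2),\qquad \operatorname{Im}s_U(k)=-p\cdot k+o(|k|).\tag{2}$$

Let $\psi\in C_c^\infty$ be radial and equal to $1$ near $0$. For $h$ smooth away from $0$ and homogeneous of degree $>-3$, define the regularized lattice sum

$$\mathcal Z(h)=\lim_{t\to\infty}\Big[\sum_{K\in\mathcal R^*\setminus0}\psi(K/t)h(K)-\frac1{|\Gamma^*|}\int\psi(k/t)h(k)\,dk\Big].\tag{3}$$

**Theorem 1.** For every defect $\nu$ and every Fermi level in the gap,

$$E_L=J+\frac{c_1}{L}+\frac{c_3}{L^3}+O\Big(\frac{\log L}{L^4}\Big),$$

where

$$c_1=\frac{2\pi q^2}{|\Gamma|}\mathcal Z\Big(\frac1{k\cdot\epsilon k}\Big),\qquad c_3=\frac{2\pi}{|\Gamma|}\mathcal Z\Big(\frac{(p\cdot k)^2-q\,k\cdot\Theta k}{k\cdot\epsilon k}-\frac{q^2\lambda_4(k)}{(k\cdot\epsilon k)^2}\Big).$$

If $\ker H=0$, then $J_L=E_L+O(L^{-5})$. In all cases $J_L=E_L+O(L^{-2+\beta})$ for every $\beta>0$.

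For $\mathcal R=\mathbb Z^3$ and scalar $\epsilon$, we get $c_1=-\alpha_Mq^2/2\epsilon$, with the Madelung constant $\alpha_M\approx2.837$. The first part of $c_3$ is then $\frac{2\pi}{3\epsilon}(q\operatorname{tr}\Theta-|p|^2)$, the familiar quadrupole and dipole correction. The second part comes from the wave-vector dependence of the dielectric function.

**Theorem 2.** Let $\Phi(x)=(\det\epsilon)^{-1/2}(x\cdot\epsilon^{-1}x)^{-1/2}$. As $R\to\infty$ in $\mathcal R$,

$$\rho_Q(R+\cdot)=\frac q{4\pi}\nabla\Phi(R)\cdot\Delta\theta+O(|R|^{-3})\quad\text{in }L^2(\Gamma).$$

For every insulator, $\Delta\theta_1,\Delta\theta_2,\Delta\theta_3$ are linearly independent. Hence if $q\ne0$, then $\int_{|x|<t}|\rho_Q|\asymp t$ as $t\to\infty$. In particular, the Cancès–Lewin conjecture fails for every isotropic insulator.

Exchange–correlation terms and relaxation of the nuclei are not treated.

### 1.4 Method and notation

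We use the idea of Xing and Lin [XL], developed for coupled cluster theory of perfect crystals. A finite-size error is the error of a punctured trapezoidal rule for a periodic function with an algebraic singularity, and Poisson summation controls it. Riemann sums also appear in the linear analysis of [GL].

Three further steps make this work without any smallness of $\nu$.

1. We replace the core of the defect by an effective charge, whose nonlinear tail decays like $|x|^{-4}$.
2. We extend the quadrature estimates to the rough coefficients that this tail produces. The leading nonlinear errors cancel under $R\mapsto-R$.
3. Convex duality turns an approximate potential into two-sided energy bounds, even when the Fermi level is an eigenvalue.

Constants may depend on the host, $\nu$, $\varepsilon_F$ and $\beta$, but never on $L$. The symbol $O(L^{-\infty})$ means $O(L^{-n})$ for every $n$. We write

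$$\langle x\rangle=1+|x|,\qquad\langle R\rangle_L=1+\operatorname{dist}(R,L\mathcal R),\qquad\mathcal R_L=\mathcal R\cap L\Gamma,\qquad\phi_R=\phi(R+\cdot).$$

The cutoff $\zeta_t=\zeta(\cdot/t)$ is smooth with values in $[0,1]$. It equals $1$ for $|x|\le t$ and $0$ for $|x|\ge2t$.

## 2. Singular quadrature

Functions of $k$ in this section are $\mathcal R^*$-periodic and may be Banach-valued. The cutoff $\psi$ has small support, and its multiples are extended periodically. Put $\Lambda_L=L^{-1}\mathcal R^*/\mathcal R^*$ and

$$\check F(R)=\frac1{|\Gamma^*|}\int_{\Gamma^*}e^{ik\cdot R}F(k)\,dk,\qquad \mathcal E_L(F)=L^{-3}\sum_{k\in\Lambda_L\setminus0}F(k)-\check F(0).$$

If $F$ is continuous and $\check F$ is summable, Poisson summation gives

$$\mathcal E_L(F)=\sum_{R\in L\mathcal R\setminus0}\check F(R)-L^{-3}F(0).\tag{4}$$

Following [XL], let $\mathcal S^\tau$ consist of the functions that are smooth off $\mathcal R^*$ and satisfy $|\partial^\alpha h|\lesssim_\alpha|k|^{\tau-|\alpha|}$ near $0$. Let $\mathcal W$ consist of the continuous $m$ with $|\check m(R)|\lesssim\langle R\rangle^{-4}$. The class $\mathcal W$ contains the smooth functions and is closed under products.

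**Lemma 3.**

(i) If $h\in\mathcal S^\tau$ and $\tau>-3$, then $|\check h(R)|\lesssim\langle R\rangle^{-3-\tau}$.

(ii) If $F=hm$ with $h\in\mathcal S^0$ and $m\in\mathcal W$, then $|\check F(R)|\lesssim\langle R\rangle^{-3}$. Also $|\mathcal E_L(e^{ik\cdot R}F)|\lesssim L^{-3}$ for $R\in\mathcal R\cap L\overline\Gamma$.

(iii) If in addition $m(0)=0$, then $|\mathcal E_L(F)|\lesssim L^{-4}\log L$.

(iv) The limit (3) exists and does not depend on $\psi$. If $h$ has degree $\tau$, then $\mathcal E_L(\psi h)=L^{-3-\tau}\mathcal Z(h)+O(L^{-\infty})$. Also $\mathcal Z(1)=-1$.

*Proof.* (i) Decompose $h=\sum_{j\ge0}h_j$ smoothly, with $h_j$ supported where $|k|\asymp2^{-j}$. Integration by parts gives $|\check h_j(R)|\lesssim_n2^{-j(3+\tau)}\langle2^{-j}R\rangle^{-n}$. Sum over $j$.

(ii) The first bound follows by convolution. For the second, first take $m=1$ and $R\in\frac32L\overline\Gamma$.

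The pieces with $2^j\ge CL$ vanish on the punctured mesh, and their total $L^1$ norm is $O(L^{-3})$. By (4), each other piece contributes at most

$$C2^{-3j}\sum_{R'\in\mathcal R\setminus0}(2^{-j}L|R'|)^{-4}\lesssim2^jL^{-4}.$$

The total is $O(L^{-3})$. Since the mesh sum is $L\mathcal R$-periodic in $R$, this and (i) also give $|\mathcal E_L(e^{ik\cdot R}h)|\lesssim\langle R\rangle_L^{-3}$ for every $R\in\mathcal R$.

For general $m$, write $\mathcal E_L(e^{ik\cdot R}F)=\sum_{R'}\mathcal E_L(e^{ik\cdot(R-R')}h)\,\check m(R')$. The terms with $R-R'\in\frac32L\overline\Gamma$ give $O(L^{-3})$. The other terms have $|R'|\gtrsim L$ and give $O(L^{-4}\log L)$.

(iii) Now $\check F(R)=\sum_{R'}\big(\check h(R-R')-\check h(R)\big)\check m(R')$. Apply (i) to $(e^{ik\cdot b_j}-1)h\in\mathcal S^1$. This shows that the difference is $O(|R'||R|^{-4})$ for $|R'|\le c|R|$. This range and its complement each contribute $O(|R|^{-4}\log|R|)$ for large $R$. Apply (4) with $F(0)=0$.

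(iv) The $t$-derivative of the bracket in (3) is a power of $t$ times the trapezoidal error, at mesh size $1/t$, of $(k\cdot\nabla\psi)h\in C_c^\infty(\mathbb R^3\setminus0)$. It is therefore $O(t^{-\infty})$. A change of $\psi$ is negligible for the same reason. At $t=L$ the bracket equals $L^{3+\tau}\mathcal E_L(\psi h)$. The value of $\mathcal Z(1)$ follows from (4). ∎

## 3. Local response of the host

Let $W$ be real and bounded, and let $G_z^W=(z-H_0-W)^{-1}$. Put $d=\min\{1,\operatorname{dist}(z,\operatorname{spec}(H_0+W))\}$. For $z$ and $\|W\|_\infty$ in bounded sets,

$$|G^W_z(x,y)|\lesssim d^{-1}e^{-cd|x-y|}\big(1+|x-y|^{-1}\big).\tag{5}$$

This is the kernel form of the Combes–Thomas estimate [CT]. To obtain it, write $G=G^\circ+G^\circ BG^\circ+G^\circ BGBG^\circ$, with $G^\circ=(\frac12\Delta-1)^{-1}$ and $B$ a bounded function. Then use the exponentially weighted $L^2$ bound for the middle factor $G$ and the explicit Yukawa kernel of $G^\circ$.

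For smooth $g$ vanishing near $+\infty$, let $\rho_g[W]$ be the diagonal of the bounded continuous kernel of $g(H_0+W)$. Let $H_0^L$ denote $H_0$ acting on $\mathbb T_L$.

**Lemma 4.** The following hold uniformly for $W,W'$ in bounded sets of $L^\infty$.

(a) If $W=W'$ within distance $t$ of $x$, then $\rho_g[W](x)-\rho_g[W'](x)=O(t^{-\infty})$. If $W-W'$ has compact support, then $g(H_0+W)-g(H_0+W')$ is trace class.

(b) If $W$ is $L\mathcal R$-periodic, the density of $g(H_0^L+W)$ is $\rho_g[W]+O(L^{-\infty})$.

*Proof.* Cut off $g$ below the spectra. The Helffer–Sjöstrand formula writes $g(H_0+W)$ as an integral of $G_z^W$ against a compactly supported weight of size $O(|\operatorname{Im}z|^\infty)$.

For (a), apply (5) to $G_z^W(W-W')G_z^{W'}$. When $W-W'$ has compact support, this is a product of two Hilbert–Schmidt operators. For (b), the torus kernel is the sum of the whole-space kernel over images, and that kernel decays faster than any power by (5). ∎

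Fix $\kappa>0$ such that $\operatorname{dist}(0,\operatorname{spec}H_0)\ge6\kappa$ and $\operatorname{spec}H\cap[-5\kappa,5\kappa]\subset\{0\}$. From now on $g=1$ on $(-\infty,-3\kappa]$ and $g=0$ on $[-2\kappa,\infty)$. Then $\gamma_0+Q=g(H)+\delta$.

Let $\mathcal U$ be the set of real $W$ with $\|W\|_\infty<\kappa$. For $W\in\mathcal U$, the operator $g(H_0+W)$ is the negative spectral projector, given by a Cauchy integral over a fixed contour. The derivative of $W\mapsto\rho_g[W]$ has the real symmetric kernel

$$\chi_W(x,y)=\frac1{2\pi i}\oint G_z^W(x,y)G^W_z(y,x)\,dz .$$

Adding a small constant $c$ to $W$ does not change the projector. Hence $\chi_{W+c}=\chi_W$ and $\chi_W1=0$. The polarizability $\chi$ is $\chi_W$ at $W=0$, and $\chi\le0$ [CL, §3].

On $\mathbb T_L$, and on $\mathbb R^3$ for compactly supported functions, we therefore have

$$\int\phi\,\chi_W\phi'=-\frac12\int dx\int_{\mathbb R^3}dy\;\chi_W(x,y)\,(\phi(x)-\phi(y))(\phi'(x)-\phi'(y)).\tag{6}$$

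By (5) and Cauchy–Schwarz, this gives on $\mathbb T_L$

$$\Big|\int\phi\,\mathcal A\phi'\Big|\lesssim\|\nabla\phi\|_2\|\nabla\phi'\|_2,\qquad D_L(\mathcal A\phi)\lesssim\|\nabla\phi\|_2^2.\tag{7}$$

Define the nonlinear part of the density and the nonlinear energy of one cell:

$$\mathcal N[W]=\rho_g[W]-\rho_0-\chi W,$$

$$\mathfrak n(W)=-\frac12\int_0^1(1-t)\int_\Gamma\int_{\mathbb R^3}(\chi_{tW}-\chi)(x,y)\,(W(x)-W(y))^2\,dy\,dx\,dt .$$

Both are unchanged when a small constant is added to $W$. At $W=0$ they vanish to second and third order respectively. The functional $\mathfrak n$ plays the role of the site energy in atomistic defect theory [EOS].

Choose $a>0$ such that $|G^W_z(x,y)|\lesssim e^{-5a|x-y|}/|x-y|$ on the contour. Let $Y$ be the Hilbert space of functions modulo constants with norm

$$\|\phi\|^2=\int e^{-a|y|}\big(|\nabla\phi|^2+|\nabla^2\phi|^2\big)\,dy .$$

An unsubscripted norm of a function always means this norm.

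**Lemma 5.** Let $T=D^3\mathfrak n(0)$. It is a bounded trilinear form on $Y$. For $A,A'\in\mathcal U\cap Y$ and $j=0,1,2$, as $j$-linear forms on $Y$,

$$D^j\mathfrak n(A)=\tfrac1{(3-j)!}T(A^{\otimes(3-j)},\cdot)+O(\|A\|^{4-j}).\tag{8}$$

Also

$$\|\mathcal N[A]-\mathcal N[A']\|_{L^\infty(\Gamma)}+\|D\mathfrak n(A)-D\mathfrak n(A')\|_{Y^*}\lesssim(\|A\|+\|A'\|)\,\|A-A'\|.\tag{9}$$

For $W\in\mathcal U\cap H^2(\mathbb T_L)$ and $\phi\in H^2(\mathbb T_L)$, with integrals over $\mathbb T_L$ and sums over $\mathcal R_L$,

$$\sum_R\mathfrak n(W_R)=\int_0^1\!\!\int W\mathcal N[tW]\,dx\,dt,\qquad \sum_RD\mathfrak n(W_R)\phi_R=\int\mathcal N[W]\,\phi.\tag{10}$$

The second identity also holds on $\mathbb R^3$, with the sum over $\mathcal R$, provided $W\in\mathcal U$, $|W|\lesssim\langle x\rangle^{-1}$, $\|W_R\|\lesssim\langle R\rangle^{-2}$ and $\|\phi\|_\infty+\sup_R\|\phi_R\|<\infty$.

*Proof.* The Sobolev inequality along a chain of unit balls gives $|\phi(y)-\phi(x)|\lesssim e^{a|y-x|}\|\phi\|$ for $x\in\Gamma$.

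Consider a derivative of order $1\le j\le4$, in directions $\phi_1,\dots,\phi_j$, of $\mathcal N[W](x)$ or of the $x$-integrand of $\mathfrak n(W)$. It is a finite sum of integrals over closed loops of at least two resolvent kernels through $x$. The $\phi_i$, and possibly bounded factors of $W$, are evaluated at the vertices.

By invariance under constants, we may replace $\phi_i$ by $\phi_i-\phi_i(x)$. The distance from $x$ to any vertex is at most the length of the loop. Each integral is therefore at most $C\,K^{*n}(0)\prod_i\|\phi_i\|$, where $n\ge2$ and $K=e^{-a|x|}/|x|\in L^1\cap L^2$.

So these derivatives extend to multilinear forms on $Y$, bounded uniformly on $\mathcal U$. Taylor's formula gives (8) and (9).

By (6), $\sum_R\mathfrak n(W_R)=\int_0^1(1-t)\frac d{dt}\big(\int W\mathcal N[tW]\big)dt$. Integration by parts gives the first identity in (10). By symmetry of $\chi_{tW}$, its derivative in the direction $\phi$ is $\int_0^1\frac d{dt}\big(t\int\phi\,\mathcal N[tW]\big)dt$. This is the second identity.

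On $\mathbb R^3$, apply the same argument to $\zeta_\ell W$ and $\zeta_\ell\phi$, and let $\ell\to\infty$. We have $\|(\zeta_\ell W)_R\|\lesssim\langle R\rangle^{-2}$ uniformly in $\ell$. So (9) gives dominated convergence, with bound $\langle R\rangle^{-4}$. ∎

## 4. The far field of a defect

### 4.1 The screening operator

Let $\mathcal A(k)=e^{-ik\cdot x}\mathcal Ae^{ik\cdot x}$ act on periodic functions, with inner product $\langle u,v\rangle=|\Gamma|^{-1}\int_\Gamma\bar uv$. It is smooth in $k$ as a map $H^2\to L^2$. It satisfies $\mathcal A(k)\ge|-i\nabla+k|^2/4\pi$ and $\mathcal A(0)1=0$. In particular it is invertible for $k\notin\mathcal R^*$.

Let $\Pi$ be the projector onto functions of mean zero. For small $k$ set

$$\mathcal B(k)=\Pi(\Pi\mathcal A(k)\Pi)^{-1}\Pi,\qquad w_k=1-\mathcal B(k)\mathcal A(k)1,\qquad\lambda(k)=\langle w_k,\mathcal A(k)w_k\rangle .$$

These are smooth in $k$, and $\mathcal A(k)w_k$ is the constant $\lambda(k)$. As in [CL], the Schur complement formula gives

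$$\mathcal A(k)^{-1}=\lambda(k)^{-1}|w_k\rangle\langle w_k|+\mathcal B(k).\tag{11}$$

We have $\lambda(0)=0$ and $\lambda(k)\ge|k|^2/4\pi$. Complex conjugation gives $w_{-k}=\overline{w_k}$, so $\lambda$ is even. This proves (1).

Put $\xi(x)=x+\theta(x)$. Differentiating (1) at $k=0$ gives $\mathcal A\xi=0$. As a map into $Y$, $k\mapsto e_k$ is smooth and $e_k=ik\cdot\xi+O(|k|^2)$, because constants vanish in $Y$.

### 4.2 Removing the core

By (F1), $U\in L^6$ and $\nabla U\in H^1$. So $U$ is continuous and tends to zero at infinity. Split

$$U=U_c+V,\qquad U_c=\zeta_{t_0}U.$$

Take $t_0$ so large that $\|V\|_\infty<\kappa/2$ and $g(H_0+V)-\gamma_0$ has operator norm below $1$.

Let $\sigma$ be the density of $g(H)+\delta-g(H_0+V)$. Each $\varphi\in\ker H$ satisfies $\varphi=-(H_0+V)^{-1}U_c\varphi$, so it decays exponentially by (5). By Lemma 4, $\sigma$ therefore decays faster than any power and is the density of a trace-class operator. Applying (F3) to $g(H_0+V)-\gamma_0$ gives $\int\sigma=N$.

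Set $\nu_*=\nu-\sigma-\Delta U_c/4\pi$. It lies in $L^2$, decays faster than any power, and has integral $q$. The equation $-\Delta U=4\pi(\rho_Q-\nu)$ becomes

$$-\mathcal AV=f,\qquad f:=\nu_*-\mathcal N[V].\tag{12}$$

Define

$$\hat f(k)=\sum_Re^{-ik\cdot R}f_R|_\Gamma,\qquad s(k)=\int f\,\overline{e_k}.$$

Let $\tilde f(k)$ be the periodic extension of $e^{-ik\cdot x}\hat f(k)$. Let $\mathcal G(k):L^2(\Gamma)\to Y$ be the linear map $\hat f(k)\mapsto e^{ik\cdot x}\mathcal A(k)^{-1}\tilde f(k)$. It is periodic in $k$. Since $e_0=0$ in $Y$, formula (11) shows that $\mathcal G\in\mathcal S^{-1}$.

**Proposition 6.**

(a) $\|V_R\|\lesssim\langle R\rangle^{-2}$, $|V|\lesssim\langle x\rangle^{-1}$, $\hat f\in\mathcal W$, and $\int f=q$.

(b) Up to a finite sum of products of a function in $\mathcal S^0$ and a function in $\mathcal W$, the function $\mathcal G\hat f$ equals the odd function

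$$h_*(k)=\psi(k)\frac{4\pi iq\,k\cdot\xi}{|\Gamma|\,k\cdot\epsilon k}.$$

Consequently, in $Y$,

$$V_R=-q\nabla\Phi(R)\cdot\xi+O(|R|^{-3}),\qquad\|V_R+V_{-R}\|\lesssim\langle R\rangle^{-3}.\tag{13}$$

(c) Near $k=0$ we have $\operatorname{Re}s=q-\frac12k\cdot\Theta_*(k)k$ and $\operatorname{Im}s=-k\cdot p_*(k)$, with $p_*\in\mathcal W$ and symmetric $\Theta_*\in\mathcal W$.

*Proof.* (a) Put $v_R=\|V_R\|$. Then $v\in\ell^2$, because $\nabla V\in H^1$. By (9), $\|f_R\|_{L^2(\Gamma)}\lesssim\langle R\rangle^{-4}+v_R^2$, which is summable. We claim that

$$V=-\frac1{|\Gamma^*|}\int_{\Gamma^*}e^{ik\cdot x}\mathcal A(k)^{-1}\tilde f(k)\,dk.\tag{14}$$

The integral converges absolutely in $H^2_{\rm loc}$. Apply the Bloch transform to the equation for $V_{b_j}-V\in H^2(\mathbb R^3)$. It shows that the two sides of (14) differ by a periodic function. Both sides tend to zero at infinity, the right side by the Riemann–Lebesgue lemma. This proves (14).

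Thus $V_R=-\sum_{R'}\check{\mathcal G}(R-R')\,f_{R'}|_\Gamma$. By Lemma 3(i),

$$v_R\lesssim\sum_{R'}\langle R-R'\rangle^{-2}\big(\langle R'\rangle^{-4}+v_{R'}^2\big).$$

Let $M(t)=\sup_{|R|\ge t}v_R$. Split the sum at $|R'|=t$ and use $\langle\cdot\rangle^{-2}\in\ell^2$. This gives

$$M(2t)\le Ct^{-2}+C\|v\|_{\ell^2(|R|\ge t)}M(t).$$

For large $t$ the last coefficient is below $1/8$. Iteration gives $M(t)\lesssim t^{-2}$, and hence $\hat f\in\mathcal W$.

Summing oscillations along a ray gives $|V|\lesssim\langle x\rangle^{-1}$. Finally, (10) with $\phi=1$ gives $\int\mathcal N[V]=0$.

(b) Near $k=0$, formula (11) gives

$$\mathcal G\hat f=\frac{s(k)}{|\Gamma|\lambda(k)}\,e_k+e^{ik\cdot x}\mathcal B(k)\tilde f(k).$$

By (10),

$$s(k)=\int\nu_*\overline{e_k}-\sum_Re^{-ik\cdot R}D\mathfrak n(V_R)\,\overline{e_k}.$$

The first term is smooth, and $\|D\mathfrak n(V_R)\|_{Y^*}\lesssim\langle R\rangle^{-4}$. Expanding $\overline{e_k}$ to second order, we obtain near $0$

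$$s(k)=q-ik\cdot P(k)+k\cdot P_2(k)k,\qquad P(k)=\int\nu_*\xi-\sum_Re^{-ik\cdot R}D\mathfrak n(V_R)\xi,\tag{15}$$

with $P,P_2\in\mathcal W$. This gives the decomposition of $\mathcal G\hat f$.

We have $\check h_*(R)=q\nabla\Phi(R)\cdot\xi+O(|R|^{-\infty})$. So (13) follows from Lemma 3(ii).

(c) By (15), it suffices to write each component $F$ of $\operatorname{Im}P$ as $k\cdot m(k)$ near $0$, with $m\in\mathcal W$.

The vectors $D\mathfrak n(V_R)\xi$ are real. Hence $F(0)=0$, and $\check F(R)$ is a fixed multiple of a component of $(D\mathfrak n(V_R)-D\mathfrak n(V_{-R}))\xi$. By (8) and (13), this is $O(\langle R\rangle^{-5})$.

Therefore $\psi F=\int e^{-ik\cdot x}\eta(x)\,dx$ near $0$, with $|\eta|\lesssim\langle x\rangle^{-5}$ and $\int\eta=0$. Write $e^{-ik\cdot x}-1$ as an integral along the segment from $0$ to $x$. This gives

$$\psi F=-ik\cdot\int e^{-ik\cdot x}\eta_1(x)\,dx,\qquad\eta_1(x)=x\int_1^\infty t^2\eta(tx)\,dt .$$

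Here $|\eta_1|\lesssim|x|^{-2}\langle x\rangle^{-2}$. So the Fourier transform of $\eta_1$, multiplied by $\psi$, lies in $\mathcal W$. ∎

By (1), $s_U(k)=s(k)-\lambda(k)\int U_ce^{-ik\cdot x}$. Hence (2) holds, with

$$p=p_*(0),\qquad\Theta=\Theta_*(0)+\frac{\epsilon}{2\pi}\int U_c.\tag{16}$$

## 5. Proof of Theorem 2

Far from the origin, $\rho_Q=-\Delta V/4\pi$. So (13) gives the stated asymptotics.

Suppose that $e\cdot\Delta\theta=0$ for a real unit vector $e$. Then $e\cdot\theta=0$, and $\mathcal A\xi=0$ gives $\chi(e\cdot x)=0$. This contradicts the identity

$$\int_\Gamma(e\cdot\nabla U_0)\;\chi(e\cdot x)=-Z.\tag{17}$$

Identity (17) is a form of the acoustic sum rule [PCM], and we now prove it. Define

$$\gamma_1(x,y)=\frac1{2\pi i}\oint\int G^0_z(x,u)\,(e\cdot u)\,G_z^0(u,y)\,du\,dz .$$

This kernel is continuous, and its diagonal is $\chi(e\cdot x)$. It is invariant under joint lattice translations, because $\oint(G_z^0)^2dz=0$. The resolvent equation gives, in distributions,

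$$\big(-\tfrac12\Delta_x+\tfrac12\Delta_y+U_0(x)-U_0(y)\big)\gamma_1(x,y)=-e\cdot(x-y)\,\gamma_0(x,y).$$

Put $x=X+h/2$ and $y=X-h/2$, so that $\Delta_x-\Delta_y=2\nabla_X\cdot\nabla_h$. Integration over $X\in\Gamma$ removes this term and leaves an identity between continuous functions of $h$. Take $h=te$, divide by $t$, and let $t\to0$. This gives (17).

So the $\Delta\theta_j$ are linearly independent. If $q\neq0$, it follows that $\int_{\Gamma+R}|\rho_Q|\asymp|R|^{-2}$ for large $R$. Summing over $R$ completes the proof. ∎

## 6. Two-sided bounds on the supercell energy

Fix $0<\beta\le1/5$ and put $r=L^\beta$. Call $W\in\mathcal U\cap H^2(\mathbb T_L)$ *admissible* if $W=V$ for $|x|\le r$. Write $\operatorname{av}$ for the mean over $\mathbb T_L$, and define

$$\Psi_L(W)=\sum_{R\in\mathcal R_L}\mathfrak n(W_R)-\frac12\int_{\mathbb T_L}W\mathcal AW+q\operatorname{av}W+\frac q{|\Gamma|L^3}\int U_c,$$

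$$\mathfrak r[W]=\mathcal N[W]-\mathcal AW-\nu_*^{\rm per}.$$

**Proposition 7.** There is a constant $C_0$ such that, for admissible $W$ and up to errors $O(L^{-\infty})$,

$$C_0+\Psi_L(W)\le E_L\le C_0+\Psi_L(W)+\tfrac12D_L(\mathfrak r[W]).$$

The same bounds hold for $J_L$ if $\ker H=0$ or if $\operatorname{av}(W+U_c^{\rm per})=0$.

*Proof.* Put $X=W+U_c^{\rm per}$ and $H^L=H_0^L+X$. For large $L$, this operator agrees with $H$ on $\{|x|\le r\}$.

*Step 1: spectrum near zero.* Write $\delta=\sum_jo_j|\varphi_j\rangle\langle\varphi_j|$, where $(\varphi_j)$ is an orthonormal basis of $\ker H$. Let $\mathcal H_L$ be the spectral subspace of $H^L$ for $[-4\kappa,4\kappa]$.

A normalized eigenfunction $\varphi\in\mathcal H_L$ with eigenvalue $E$ satisfies $\varphi=(E-H_0^L-W)^{-1}U_c^{\rm per}\varphi$. By (5), it decays exponentially on $L\Gamma$, uniformly in $L$. By local elliptic estimates, $\zeta_{r/2}\varphi$ is then an approximate eigenfunction of $H$ with error $O(L^{-\infty})$. The choice of $\kappa$ forces $E=O(L^{-\infty})$ and puts $\zeta_{r/2}\varphi$ within $O(L^{-\infty})$ of $\ker H$.

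Conversely, $H^L(\zeta_{r/2}\varphi_j)=O(L^{-\infty})$. Thus $\dim\mathcal H_L=\dim\ker H$ for large $L$. Projecting and orthonormalizing gives an orthonormal basis $\varphi_j^L=\zeta_{r/2}\varphi_j+O(L^{-\infty})$ of $\mathcal H_L$. The error bound holds in $H^2$, hence uniformly.

*Step 2: a trial state.* Put

$$\gamma_L=g(H^L)+\sum_jo_j|\varphi_j^L\rangle\langle\varphi_j^L|,\qquad g_1(t)=tg(t).$$

By Step 1, both $\operatorname{Tr}H^L\gamma_L$ and $\inf_{0\le\gamma\le1}\operatorname{Tr}H^L\gamma$ equal $\operatorname{Tr}g_1(H^L)+O(L^{-\infty})$.

Apply Lemma 4. For $|x|\le r/2$, compare $X$ with $U$ and $W$ with $V$. In the rest of $L\Gamma$, compare $X$ with $W$. Up to $O(L^{-\infty})$, we obtain

$$\rho_{\gamma_L}=\rho_g[W]+\sigma^{\rm per},\qquad\operatorname{Tr}g_1(H^L)=\operatorname{Tr}g_1(H_0^L+W)+\int_{\mathbb R^3}\big(\rho_{g_1}[U]-\rho_{g_1}[V]\big).\tag{18}$$

The projector $g(H_0^L+tW)$ has rank $ZL^3$ for $0\le t\le1$. So $\operatorname{Tr}\gamma_L\,-ZL^3\to N$. Since $\operatorname{Tr}\gamma_L$ lies in the discrete set $\mathbb Z+\sum_jo_j$, it equals $ZL^3+N$ for large $L$.

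*Step 3: duality.* Put $\tilde U=U_0+X$ and $\tilde\mu=\mu+\nu^{\rm per}$. Completing the square gives, for every $\gamma$,

$$\begin{aligned}\mathcal F_L^\nu(\gamma)={}&\operatorname{Tr}H^L\gamma-\int\tilde U\tilde\mu+\operatorname{av}X\int(\tilde\mu-\rho_\gamma)-\frac1{8\pi}\int|\nabla\tilde U|^2\\&+\tfrac12D_L\big(\rho_\gamma-\tilde\mu+\Delta\tilde U/4\pi\big).\end{aligned}\tag{19}$$

At fixed charge, $\int(\tilde\mu-\rho_\gamma)=q$. For a lower bound, drop the last term and minimize the first. For an upper bound, take $\gamma=\gamma_L$. By (18), the argument of $D_L$ is then $\mathfrak r[W]+O(L^{-\infty})$.

The same identity with $\nu=0$ and $X=0$ determines both infima of $\mathcal F_L^0$ up to $O(L^{-\infty})$, by Lemma 4(b). Subtract it and use the equation for $U_0$. The lower bound for $E_L$ becomes

$$\operatorname{Tr}g_1(H^L)-\operatorname{Tr}g_1(H_0^L)-\int X\rho_0-\int(U_0+X)\nu+q\operatorname{av}X-\frac1{8\pi}\int|\nabla X|^2.$$

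The quantities $\int(U_0+X)\nu$ and $\int(|\nabla X|^2-|\nabla W|^2)$ do not depend on $L$ or $W$. Integrating over the coupling constant, and using Lemma 4(b) and (10), gives

$$\operatorname{Tr}g_1(H_0^L+W)-\operatorname{Tr}g_1(H_0^L)=\int W\rho_0+\frac12\int W\chi W+\sum_{R\in\mathcal R_L}\mathfrak n(W_R)+O(L^{-\infty}).$$

With (18), this shows that the lower bound is $C_0+\Psi_L(W)$.

Without the charge constraint, the part of (19) to be minimized is $\operatorname{Tr}(H^L-\operatorname{av}X)\gamma$. If $\operatorname{av}X=0$, nothing changes. If $\ker H=0$, then $H^L$ has no spectrum in $[-4\kappa,4\kappa]$ and $|\operatorname{av}X|<2\kappa$, so $\gamma_L$ is still the minimizer. ∎

## 7. Proof of Theorem 1

### Step 1: the trial potential

Replace the integral (14) by its punctured trapezoidal rule:

$$V^L=-L^{-3}\sum_{k\in\Lambda_L\setminus0}e^{ik\cdot x}\mathcal A(k)^{-1}\tilde f(k)-L^{-3}\mathcal B(0)\tilde f(0).$$

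This function is real and $L\mathcal R$-periodic, with mean zero. It solves

$$-\mathcal AV^L=f^{\rm per}-\operatorname{av}f^{\rm per}.\tag{20}$$

Put $u^0=V^L-V-(V^L-V)(0)$. For $R\in\mathcal R\cap L\overline\Gamma$, Proposition 6(b) and Lemma 3(ii) give

$$u^0_R=-\mathcal E_L(e^{ik\cdot R}h_*)+O(L^{-3})\quad\text{in }Y.$$

The first term is odd in $R$. Its increments under $R\mapsto R+b_j$ are $O(L^{-3})$, by Lemma 3(ii) applied to $(e^{ik\cdot b_j}-1)h_*\in\mathcal S^0$. Hence

$$\|u^0_R\|\lesssim\langle R\rangle L^{-3},\qquad\|u_R^0+u_{-R}^0\|\lesssim L^{-3},\qquad|u^0(x)|\lesssim\langle x\rangle^2L^{-3}\ \text{ on }L\Gamma.$$

Define

$$\omega=(\zeta_ru^0)^{\rm per},\qquad W=V^L-(V^L-V)(0)-\omega,\qquad u=W-V.$$

On $L\Gamma$ we have $u=(1-\zeta_r)u^0$. So $W$ is admissible for large $L$, and $\operatorname{av}W=O(1/L)$. Also

$$\|\nabla\omega\|_{L^2(\mathbb T_L)}^2\lesssim r^5L^{-6}\le L^{-5}.\tag{21}$$

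For $R\in\mathcal R\cap L\overline\Gamma$,

$$\|u_R\|\lesssim\langle R\rangle L^{-3},\qquad\text{and}\qquad\|u_R+u_{-R}\|\lesssim L^{-3}\ \text{ if }|R|\ge3r.\tag{22}$$

By (13) and periodicity, for all $R\in\mathcal R$,

$$\|W_R\|\lesssim\langle R\rangle_L^{-2},\qquad\|W_R+W_{-R}\|\lesssim\langle R\rangle_L^{-3}.\tag{23}$$

### Step 2: the residual

We use the following criterion on $\mathbb T_L$:

$$\|\varrho\|_2\le\eta\ \text{ and }\ \Big|\int\varrho\phi\Big|\le\eta\|\nabla\phi\|_{H^1}\ \text{ for all }\phi\in H^2\quad\Longrightarrow\quad D_L(\varrho)\lesssim\eta^2.\tag{24}$$

To see it, take $\phi$ to be the Coulomb potential of $\varrho$. This gives $D_L(\varrho)\lesssim\eta\,(D_L(\varrho)^{1/2}+\eta)$.

By (12) and (20), $\mathfrak r[W]=\varrho+\mathcal A\omega+\text{const}$, where $\varrho=\mathcal N[W]-\mathcal N[V]^{\rm per}$. By (10),

$$\int_{\mathbb T_L}\varrho\phi=\sum_{R\in\mathcal R_L}\ell_R\phi_R,\qquad\ell_R=D\mathfrak n(W_R)-\sum_{R'\in R+L\mathcal R}D\mathfrak n(V_{R'}).$$

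By (9) and (22), both $\|\ell_R\|_{Y^*}$ and $\|\varrho_R\|_{L^\infty(\Gamma)}$ are $O(\langle R\rangle^{-1}L^{-3})$. This bound has $\ell^2(\mathcal R_L)$ norm $O(L^{-5/2})$. Moreover $\sum_{\mathcal R_L}\|\phi_R\|^2\lesssim\|\nabla\phi\|_{H^1}^2$.

So (24), (7) and (21) give $D_L(\mathfrak r[W])\lesssim L^{-5}$. By Proposition 7,

$$E_L=C_0+\Psi_L(W)+O(L^{-5}).\tag{25}$$

The same holds for $J_L$ if $\ker H=0$.

For general $H$, take $W'=W-b(1-\zeta_r^{\rm per})$, with $b=O(1/L)$ chosen so that $\operatorname{av}(W'+U_c^{\rm per})=0$. Then $W'$ is admissible, and $\|\nabla(W'-W)\|_{H^1}^2\lesssim rL^{-2}$. By (7), (9), (10) and (24), $D_L(\mathfrak r[W'])\lesssim rL^{-2}$. Proposition 7 gives $J_L=E_L+O(L^{-2+\beta})$.

This proves both claims about $J_L$. It remains to evaluate $\Psi_L(W)$.

We have $\int\nu_*W=\int\nu_*V+O(L^{-\infty})$. With (12) and (10), this gives

$$\Psi_L(W)=\int\nu_*V+K_L+X_L+\frac q{|\Gamma|L^3}\int U_c+O(L^{-\infty}),\tag{26}$$

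where

$$K_L=-\frac12\int_{\mathbb T_L}W\mathcal AW-\int_{\mathbb R^3}f\,(W-\operatorname{av}W),\qquad X_L=\sum_{R\in\mathcal R_L}\mathfrak n(W_R)-\sum_{R\in\mathcal R}D\mathfrak n(V_R)W_R .$$

### Step 3: the nonlinear term

Let $X_\infty=\sum_{R\in\mathcal R}\big[\mathfrak n(V_R)-D\mathfrak n(V_R)V_R\big]$. Then

$$X_L-X_\infty=\sum_{R\in\mathcal R_L}\big[\mathfrak n(W_R)-\mathfrak n(V_R)-D\mathfrak n(V_R)u_R\big]-\sum_{R\notin\mathcal R_L}\big[\mathfrak n(V_R)+D\mathfrak n(V_R)u_R\big].$$

There are $O(L^2)$ lattice points on $\partial(L\Gamma)$, and each contributes $O(L^{-6})$. We remove them, so that both sums run over sets symmetric under $R\mapsto-R$.

By (8) and (22), a term of the first sum equals

$$\tfrac12T(V_R,u_R,u_R)+\tfrac16T(u_R,u_R,u_R)+O(\langle R\rangle^{-2}L^{-6}).$$

Each term is $O(L^{-6})$, so the range $|R|<3r$ contributes $O(L^{-5})$. For $|R|\ge3r$, (13) and (22) show that the terms at $R$ and $-R$ add up to $O(\langle R\rangle^{-1}L^{-6})$. The first sum is therefore $O(L^{-4})$.

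A term of the second sum equals

$$-\tfrac13T(V_R,V_R,V_R)+\tfrac12T(V_R,V_R,W_R)+O(|R|^{-6}\langle R\rangle_L^{-2}).$$

By (13) and (23), the terms at $R$ and $-R$ add up to $O(|R|^{-4}\langle R\rangle_L^{-3})$. Summing over one translate of the supercell at a time gives $O(L^{-4}\log L)$. Thus

$$X_L=X_\infty+O(L^{-4}\log L).\tag{27}$$

### Step 4: the quadratic term

As a function of $W$, the quantity $K_L$ is quadratic and invariant under adding constants. By (20), it is stationary at $V^L$. So (7) and (21) give

$$K_L=-\frac12\int_{\mathbb R^3}fV^L+O(L^{-5}).$$

Put $F(k)=|\Gamma|\langle\tilde f(k),\mathcal A(k)^{-1}\tilde f(k)\rangle$. Take the support of $\psi$ small enough for Proposition 6(c) to hold there. By (11) and $\hat f\in\mathcal W$,

$$F=F_{\rm s}+m,\qquad F_{\rm s}=\frac{\psi\,|s|^2}{|\Gamma|\lambda},\qquad m\in\mathcal W,\qquad m(0)=|\Gamma|\langle\tilde f(0),\mathcal B(0)\tilde f(0)\rangle .$$

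The definition of $V^L$ gives $-\int fV^L=L^{-3}\big(\sum_{k\in\Lambda_L\setminus0}F(k)+m(0)\big)$. Applying (4) to $m$, we obtain

$$K_L=\tfrac12\check F(0)+\tfrac12\mathcal E_L(F_{\rm s})+O(L^{-4}).\tag{28}$$

By Proposition 6(c), $|s(k)|^2=q^2+k\cdot S(k)k$ with $S\in\mathcal W$ and $S(0)=p\otimes p-q\,\Theta_*(0)$. Hence, by (1),

$$F_{\rm s}=\psi h_{-2}+\psi h_0+\sum_{i,j}\frac{\psi\,k_ik_j}{|\Gamma|\lambda}\big(S_{ij}(k)-S_{ij}(0)\big)+F_2,$$

where $F_2\in\mathcal S^2$ and

$$h_{-2}=\frac{4\pi q^2}{|\Gamma|\,k\cdot\epsilon k},\qquad h_0=\frac{4\pi}{|\Gamma|}\Big(\frac{k\cdot S(0)k}{k\cdot\epsilon k}-\frac{q^2\lambda_4(k)}{(k\cdot\epsilon k)^2}\Big).$$

Apply Lemma 3(iv) to the first two terms and Lemma 3(iii) to the sum. Apply Lemma 3(i) and (4) to $F_2$. The result is

$$\mathcal E_L(F_{\rm s})=\frac{\mathcal Z(h_{-2})}L+\frac{\mathcal Z(h_0)}{L^3}+O(L^{-4}\log L).\tag{29}$$

### Step 5: conclusion

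By definition, $\frac12\mathcal Z(h_{-2})=c_1$. By (16) and $\mathcal Z(1)=-1$,

$$\tfrac12\mathcal Z(h_0)+\frac q{|\Gamma|}\int U_c=c_3 .$$

Combining (25)–(29) gives $E_L=C+c_1/L+c_3/L^3+O(L^{-4}\log L)$ for some constant $C$. Since $J_L-E_L\to0$, (F2) gives $C=J$.

The periodic Coulomb kernel in [CDL] differs from ours by a positive constant of order $1/L$. This does not affect the last step: their supercell defect energy lies between $J_L-o(1)$ and $E_L+O(1/L)$, so it also tends to $C$. ∎

## References

- [BO] J. Braun, C. Ortner, *Sharp uniform convergence rate of the supercell approximation of a crystalline defect*, arXiv:1811.08741.
- [CDL] É. Cancès, A. Deleurence, M. Lewin, *A new approach to the modeling of local defects in crystals: the reduced Hartree–Fock case*, Commun. Math. Phys. 281 (2008), 129–177.
- [CL] É. Cancès, M. Lewin, *The dielectric permittivity of crystals in the reduced Hartree–Fock approximation*, Arch. Ration. Mech. Anal. 197 (2010); arXiv:0903.1944.
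- [CLT] É. Cancès, A. Levitt, J. Thomas, *Decay of interatomic force constants in the reduced Hartree–Fock model*, arXiv:2506.09595.
- [CT] J.-M. Combes, L. Thomas, Commun. Math. Phys. 34 (1973), 251–270.
- [EOS] V. Ehrlacher, C. Ortner, A. Shapeev, *Analysis of boundary conditions for crystal defect atomistic simulations*, Arch. Ration. Mech. Anal. 222 (2016).
- [FNV] C. Freysoldt, J. Neugebauer, C. G. Van de Walle, Phys. Rev. Lett. 102 (2009), 016402.
- [GL] D. Gontier, S. Lahbabi, *Supercell calculations in the reduced Hartree–Fock model for crystals with local defects*, arXiv:1512.08636.
- [HLS] C. Hainzl, M. Lewin, É. Séré, *Existence of a stable polarized vacuum in the Bogoliubov–Dirac–Fock approximation*, Commun. Math. Phys. 257 (2005), 515–562.
- [LG] M. Leslie, M. J. Gillan, J. Phys. C 18 (1985), 973.
- [MP] G. Makov, M. C. Payne, Phys. Rev. B 51 (1995), 4014.
- [PCM] R. M. Pick, M. H. Cohen, R. M. Martin, Phys. Rev. B 1 (1970), 910.
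- [XL] X. Xing, L. Lin, *Finite-size effects in periodic coupled cluster calculations*, arXiv:2302.06043.
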